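\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Div}{div}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
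\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}
\title[Splinters need not be of log canonical type]{Splinters of mixed
characteristic need not be of log canonical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct a smooth projective surface $X$ over $\mathbf{Z}$ that is
  globally $+$-regular over $\mathbf{Z}_p$ for every odd prime $p$, but carries
  no boundary $\Delta$ such that $(X,\Delta)$ is log canonical and $K_X+\Delta$
  is numerically trivial. This gives a negative solution to a problem of Bhatt,
  Ma, Patakfalvi, Schwede, Tucker, Waldron, and Witaszek. Cones over $X$ give
  four-dimensional complete local splinters of mixed characteristic that admit
  no log canonical boundary. By a theorem of Schwede and Smith, there are no
  such examples among varieties of positive characteristic. The main ingredient
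  is a criterion that deduces the splinter property from the simple
  connectedness of the complement of an anticanonical curve in the generic
  fiber. We also prove that section rings of smooth projective splinters over
  $\mathbf{Z}_p$ are splinters.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation}
A Noetherian scheme $X$ is a \textsl{splinter} if $\cO_X \to \pi_*\cO_Y$ splits
for every finite surjective morphism $\pi\colon Y \to X$. Normal projective
schemes over $\ZZ_p$ with this property are also called \textsl{globally
$+$-regular} \cite{BMP23}.

In characteristic $p$, the splinter property produces boundary divisors. Indeed,
a normal variety over an $F$-finite field that is a splinter is Frobenius split.
Schwede and Smith showed that a Frobenius splitting determines an effective
$\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is log canonical and
$K_X+\Delta \sim_\QQ 0$ \cite[Theorem 4.3]{SS10}. In particular, the local rings
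of $X$ are of \textsl{log canonical type}: they carry an effective divisor that
makes them into log canonical pairs.\medskip

Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron, and Witaszek conjectured that
projective globally $+$-regular schemes are of log Fano type
\cite[Conjecture 6.17]{BMP23}; see also \cite[\S3]{OPT26}. Directly after
stating the conjecture, they single out a more basic problem, which is specific
to mixed characteristic: even for nonsingular $X$, no construction was known of
a boundary $\Delta$ with $(X,\Delta)$ log canonical and $K_X+\Delta\sim_\QQ 0$.

The known local results in this direction need a $\QQ$-Gorenstein hypothesis.
Complete local splinters are perfectoid pure. Normal $\QQ$-Gorenstein perfectoid
pure rings are log canonical, by \cite[Theorem C]{BMP24} when the index is prime
to $p$ and by \cite[Theorem A]{CFM26} in general.

\subsection{Main results}
We show that the boundary need not exist, either globally or locally.

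\begin{alphthm}\label{thm:main}
  There is a smooth projective $\ZZ$-scheme $X$, whose fibers are rational
  surfaces, with the following properties. Let $L$ be any ample line bundle on
  $X$, let $S = \bigoplus_{m\ge0} H^0(X,L^m)$, and let $\widehat{S}_p$ be the
  completion of $S$ at the maximal ideal $(p)+S_{>0}$.
  \begin{enumerate}[label=\((\roman*)\)]
    \item For every odd prime $p$, the scheme $X_{\ZZ_p}$ and the ring
      $\widehat{S}_p$ are splinters. The ring $S[1/2]$ is also a splinter.
    \item Let $K$ be $\QQ$ or $\QQ_p$. There is no effective $\RR$-divisor
      $\Delta$ on $X_K$ such that $(X_K,\Delta)$ is log canonical and
      $K_{X_K}+\Delta$ is numerically trivial.
    \item The rings $S\otimes\QQ$ and $\widehat{S}_p$ are not of log canonical
      type, even if real boundaries are allowed.
  \end{enumerate}
\end{alphthm}

A fortiori, \cite[Conjecture 6.17]{BMP23} fails for $X_{\ZZ_p}$. By
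\cite[Theorem A]{CFM26}, it also follows that the perfectoid pure ring
$\widehat{S}_p$ does not underlie any log $\QQ$-Gorenstein perfectoid pure
pair.\medskip

The splinter property in Theorem \ref{thm:main} comes from the following
criterion. From now on, $V$ is the ring of Witt vectors of a finite field of
characteristic $p$, and $K$ is its fraction field unless we say otherwise.

\begin{alphthm}\label{thm:criterion}
  Suppose that $p$ is odd. Let $X$ be a smooth projective $V$-scheme with
  geometrically connected fibers of dimension two. Let $D\in\lvert-K_X\rvert$ be
  flat over $V$, with geometrically integral fibers of self-intersection zero.
  Assume the following:
  \begin{enumerate}[label=\((\alph*)\)]
    \item $D\cdot Z>0$ for every integral curve $Z\subseteq X_{\bar K}$ other
      than $D_{\bar K}$.
    \item The \'etale fundamental group of $X_{\bar K}\smallsetminus D_{\bar K}$
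      is trivial.
  \end{enumerate}
  Then $X$ is a splinter.
\end{alphthm}

Note that $(X,D)$ is not required to be log canonical. The closest earlier
results on global $+$-regularity that we know concern del Pezzo surfaces
\cite{Onu26} and Fano hypersurfaces \cite{Yos26}, where $-K_X$ is ample. In
Theorem \ref{thm:criterion}, $-K_X$ is neither big nor semiample. For the same
reason, the usual vanishing theorems do not let us pass from $X$ to a cone over
$X$. We use the following result instead, which holds for all $p$.

\begin{alphthm}\label{thm:cone}
  Let $X$ be a smooth projective $V$-scheme with geometrically connected fibers,
  and let $L$ be an ample line bundle on $X$. If $X$ is a splinter, then so are
  $\PP(\cO_X\oplus L)$ and the section ring $\bigoplus_{m\ge0}H^0(X,L^m)$.
\end{alphthm}

We do not know whether Theorem \ref{thm:criterion} holds for $p=2$.

\subsection{The example}
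The surface in Theorem \ref{thm:main} is an integral model of a surface of a
familiar kind. Gongyo and Takagi observed that the blowup of $\PP^2_\CC$ at nine
general points of a cuspidal cubic is not of Calabi--Yau type
\cite[Remark 5.10]{GT16}. What we add is that such a surface can have a model
that is a splinter.

\begin{example}\label{ex:cusp}
  Let $C\subseteq\PP^2_\ZZ$ be the cubic $y^2z=x^3$. Its fibers are
  geometrically integral, with a cusp at $(0:0:1)$. The complement of the cusp
  is smooth and is parametrized by $P_u=(u:1:u^3)$. Blow up the sections
  $P_1,\ldots,P_9$ one after another, each time viewing $P_i$ as a section of
  the strict transform of $C$. The result $X$ is smooth and projective over
  $\ZZ$. The strict transform $D\cong C$ is anticanonical, and $D^2=0$ on each
  fiber. We check conditions $(a)$ and $(b)$ of Theorem \ref{thm:criterion}
  over $\CC\cong\bar\QQ_p$.

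  Suppose that $Z\ne D$ is an integral curve with $D\cdot Z=0$. Then $Z$ is
  disjoint from $D$. Its image is therefore a plane curve $\{\Phi=0\}$ of some
  degree $d\ge1$ that meets $C$ only within $\{P_1,\ldots,P_9\}$. The polynomial
  $\Phi(u,1,u^3)$ has degree $3d$, because $\Phi$ does not vanish at the cusp,
  and it has no term of degree $3d-1$. Its roots thus add up to zero. This is
  impossible, since they lie in $\{1,\ldots,9\}$. Hence $(a)$ holds.

  The group $\pi_1(\PP^2\smallsetminus C)$ surjects onto
  $\pi_1(X\smallsetminus D)$. It is normally generated by a meridian of $C$,
  because $\PP^2$ is simply connected and $C$ is irreducible. A small disc that
  meets $C$ transversally at $P_1$ lifts to a disc in $X\smallsetminus D$. The
  meridian therefore maps to $1$, which gives $(b)$.
\end{example}

\subsection{Description of proof}
Let $X^+$ be the absolute integral closure of $X$. If $X$ is not a splinter,
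then a nonzero class in $H^1(D,\cO_D/p^n)$ becomes the coboundary of a \v{C}ech
cochain $F$ on the nonreduced scheme $D\times_XX^+$. We show that $F$ nearly
descends to $D$.

If $g$ lies in the inertia group of a horizontal divisor $Z$ of $X^+$, then
$gF-F$ is a global function on $D\times_XX^+$ modulo $p^n$ that vanishes along
$Z$. When $Z$ does not lie over $D$, condition $(a)$ makes $Z+mD$ big for
$m\gg0$. Bhatt's vanishing theorem \cite{Bha20} then forces $gF-F$ to be almost
zero (Proposition \ref{prop:key}). By condition $(b)$, these inertia groups
generate the geometric Galois group. This use of positivity on covers is in the
spirit of Nori's weak Lefschetz theorem \cite{Nor83}.

We then localize at the generic point of the closed fiber of $D$. There,
Scholze's $v$-descent \cite{Sch17} moves $F$ into a Kummer tower. The standard
eigenspace computation in such towers, which goes back to Tate and Faltings,
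descends $F$ to $D$ at the cost of a factor $1-\zeta_p$. This factor has smaller
valuation than $p$ when $p$ is odd, and we get a contradiction.

For Theorem \ref{thm:cone}, we build a splitting from a logarithmic derivative
on a semistable curve. This is modeled on Coleman's description of the
Hodge--Tate map \cite{Col84} and on the use of curve fibrations and Jacobians in
\cite{Bha15}.

\subsection*{Conventions}
Let $\bar V$ be the integral closure of $V$ in $\bar K$, with valuation $v$
normalized by $v(p)=1$. For a $V$-scheme $Y$, we put $Y_n=Y\otimes_VV/p^n$, so
that $Y_1$ is the closed fiber. A prime divisor is \textsl{horizontal} if it is
flat over $V$. We often omit pullbacks of divisors and line bundles from the
notation.

For an integral scheme $X$, we write $X^+$ for its normalization in a fixed
algebraic closure of its function field, and $\cO^+$ for the pushforward of
$\cO_{X^+}$ to $X$. A \textsl{finite cover} of $X$ is its normalization in a
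finite subextension. The letter $\delta$ always denotes a positive rational
number. Fractional powers of functions on $X^+$ are well defined up to roots of
unity.

\section{Preliminaries}
\subsection{Absolute integral closures}
We use three theorems of Bhatt, which we state in the limit over all finite
covers.

\begin{theorem}[{\cite[Theorems 1.1, 1.3, and 1.11]{Bha20}}]\label{thm:bhatt}
  \leavevmode
  \begin{enumerate}[label=\((\roman*)\)]
    \item Let $T$ be an excellent local domain of mixed characteristic $(0,p)$.
      Every system of parameters of $T/p$ is a regular sequence on $T^+/p$.
    \item Let $Y$ be an integral flat projective $V$-scheme of relative
      dimension $d$, and let $M$ be an ample line bundle on $Y$. Then
      $H^i(Y^+,M^{-1}/p^n)=0$ for $i<d$.
    \item Let $Y$ be an integral flat $V$-scheme that is proper over an affine
      flat $V$-scheme of finite type. Then
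      $R\Gamma(Y^+,\cO/p^n)=H^0(Y^+,\cO)/p^n$.
  \end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:almostzero}
  Let $(T,\fm)$ be the local ring at a closed point of the closed fiber of a
  smooth scheme over the ring of integers $V'$ of a finite extension of $K$. Let
  $0\ne s\in T$, let $Q$ be an $\fm$-power torsion $T$-module, and let $q\in Q$.
  If $s^\delta(q\otimes1)=0$ in $Q\otimes_TT^+$ for all $\delta$, then $q=0$.
\end{lemma}
\begin{proof}
  Extend a uniformizer of $V'$ to a regular system of parameters of $T$. This
  sequence is regular on $T^+$ by Theorem \ref{thm:bhatt}$(i)$, so
  $\Tor_1^T(T/\fm,T^+)=0$. Hence $-\otimes_TT^+$ is exact on $\fm$-power torsion
  modules, and $T^+/\Ann(q)T^+$ embeds in $Q\otimes_TT^+$. If $q\ne0$, we get
  $s^\delta\in\fm T^+$ for all $\delta$. This is impossible, as one sees by
  extending the $\fm$-adic order to a $\QQ$-valued valuation on $T^+$.
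\end{proof}

\begin{lemma}\label{lem:roots}
  Let $R$ be a local domain of mixed characteristic $(0,p)$, and let $y\in R^+$
  lie in the radical of $(w_1,\ldots,w_r)R^+$. Given $n$, we have
  $y\in(p^n,w_1^{1/N},\ldots,w_r^{1/N})R^+$ for all $N\gg0$.
\end{lemma}
\begin{proof}
  The $p$-adic completion of $R^+$ is perfectoid \cite[Lemma 3.10]{BMS18}. The
  $p$-adic completion of $R^+/(w_1^{1/p^\infty},\ldots,w_r^{1/p^\infty})$ is then
  perfectoid as well, and hence reduced
  \cite[\S2.1.3 and Proposition 2.1.11]{CS24}. Thus $y$ maps to zero in it. Now
  reduce modulo $p^n$.
\end{proof}

\subsection{Splinters}
The following criterion is standard; compare \cite[\S\S4 and 6]{BMP23}.

\begin{lemma}\label{lem:criterion}
  Let $X$ be a smooth projective $V$-scheme with geometrically connected fibers
  of dimension $d$, and write $\omega_X=\omega_{X/V}$. Then $X$ is a splinter if
  and only if the map
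  \[
    V/p^n\cong H^d(X_n,\omega_X)\longrightarrow H^d(X,\omega_X\otimes\cO^+/p^n)
  \]
  is injective for every $n$. In that case,
  $H^d(X_n,\omega_X)\to H^d(Y_n,\mu^*\omega_X)$ is injective for every
  alteration $\mu\colon Y\to X$.
\end{lemma}
\begin{proof}
  It suffices to test the splinter property on finite covers $\pi\colon Y\to X$.
  Grothendieck duality gives
  $\Hom_X(\pi_*\cO_Y,\cO_X)=\Hom_V(H^d(Y,\pi^*\omega_X),V)$. Thus
  $\cO_X\to\pi_*\cO_Y$ splits if and only if
  $V=H^d(X,\omega_X)\to H^d(Y,\pi^*\omega_X)$ splits. This happens if and only
  if the latter map is injective modulo every $p^n$. Top cohomology commutes
  with reduction modulo $p^n$, so the first assertion follows by taking the
  colimit over $Y$.

  For an alteration $\mu$, apply Theorem \ref{thm:bhatt}$(iii)$ over the affine
  open subsets of $X$. It shows that the derived pushforward of
  $\cO_{Y^+}/p^n$ to $X$ is $\cO^+/p^n$. The displayed map is therefore the
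  pullback to $H^d(Y^+,\omega_X/p^n)$, which factors through
  $H^d(Y_n,\mu^*\omega_X)$.
\end{proof}

\subsection{Galois descent with ramification}
The next lemma is $v$-descent written in terms of Galois cocycles.

\begin{lemma}\label{lem:descent}
  Let $P\supseteq\bar V$ be a normal domain in which $p$ is not a unit and whose
  $p$-adic completion is perfectoid. Put $H=\Aut(P^+/P)$, and let
  $\varpi\in\bar V$ satisfy $v(\varpi)>0$.
  \begin{enumerate}[label=\((\roman*)\)]
    \item If $F\in P^+/p^n$ is $H$-invariant, then $\varpi F\in P/p^n$.
    \item Let $b\colon H\to P^+/p^n$ be a locally constant $1$-cocycle. Suppose
      that $b_g\in\fq(P^+/p^n)$ whenever $\fq\not\ni p$ is a prime of $P^+$ and
      $g\in H$ is congruent to the identity modulo $\fq$. Then there is
      $\beta\in P^+/p^n$ with $\varpi b_g=g\beta-\beta$ for all $g\in H$.
  \end{enumerate}
\end{lemma}
\begin{proof}
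  In this proof, ``almost'' refers to the maximal ideal of $\bar V$. For an
  affinoid perfectoid space $\cY$, let $A(\cY)$ be the ring of global sections
  of the integral structure sheaf. By
  \cite[Theorem 8.7 and Proposition 8.8]{Sch17}, the augmented \v{C}ech complex
  \[
    0\longrightarrow A(\cX)\longrightarrow A(\cY)\longrightarrow
    A(\cY\times_\cX\cY)\longrightarrow\cdots
  \]
  is almost exact for any surjection $\cY\to\cX$ of affinoid perfectoid spaces
  over $\CC_p$. Its terms are $p$-torsion-free, so it remains almost exact
  modulo $p^n$. Moreover, congruences modulo $p^n$ in these rings can be checked
  at points with values in pairs $(\Omega,\Omega^+)$, where $\Omega$ is a
  complete algebraically closed field and $\Omega^+$ is an open bounded
  valuation subring.

  Now let $\cX$ and $\cY$ be the adic generic fibers of the $p$-adic completions
  of $P$ and $P^+$. Then $A(\cX)/p^n$ and $A(\cY)/p^n$ are almost isomorphic to
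  $P/p^n$ and $P^+/p^n$. The $(\Omega,\Omega^+)$-points of $\cY$ are the
  $\bar V$-algebra maps $y\colon P^+\to\Omega^+$, and similarly for $\cX$. Every
  map $P\to\Omega^+$ extends to $P^+$ by integrality. Since $P$ is normal, any
  two extensions $y_0,y_1$ satisfy $y_1=y_0\circ g$ for some $g\in H$. Hence
  both $\cY\to\cX$ and
  \[
    \cZ\coloneqq\underline{H}\times\cY\longrightarrow\cY\times_\cX\cY,\qquad
    (g,y)\longmapsto(y,y\circ g)
  \]
  are surjections of affinoid perfectoid spaces. An $H$-invariant $F$ is
  therefore a \v{C}ech $0$-cocycle for $\cY\to\cX$. This proves $(i)$.

  For $(ii)$, view $b$ as an element of $A(\cZ)/p^n$. We claim that $y(b_g)$
  depends only on the pair $(y,y\circ g)$. Suppose that $y\circ g'=y\circ g$,
  and put $h=g'g^{-1}$. Then $h$ is congruent to the identity modulo $\ker(y)$,
  so $y(b_h)=0$ and
  \[
    y(b_{g'})=y(b_h+hb_g)=y(b_g).
  \]
  This proves the claim. By almost exactness for $\cZ\to\cY\times_\cX\cY$, the
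  element $\varpi^{1/3}b$ comes from $A(\cY\times_\cX\cY)/p^n$. It is a \v{C}ech
  $1$-cocycle for $\cY\to\cX$, because
  $y(b_{gg'})=y(b_g)+(y\circ g)(b_{g'})$. Hence $\varpi b$ is the \v{C}ech
  coboundary of some $\beta\in P^+/p^n$. Pulling back to $\cZ$ gives
  $\varpi b_g=g\beta-\beta$.
\end{proof}

\section{Functions vanishing along a horizontal divisor}\label{sect:key}
In this section and the next, $X$ and $D$ are as in Theorem
\ref{thm:criterion}. Let $\xi$ be the generic point of $D_1$, put
$R=\cO_{X,\xi}$, and let $s\in R$ be an equation of $D$. Then $R$ is a
two-dimensional regular local ring with maximal ideal $(p,s)$, and
$\cO^+_\xi=R^+$.

The divisor $D$ is nef on both fibers of $X$. The element $p$ and a local
equation of $D$ form a regular sequence on every finite cover, by normality. We
therefore have an exact sequence
\begin{equation}\label{eq:ses}
  0\longrightarrow\cO^+(-D)/p^n\longrightarrow\cO^+/p^n\longrightarrow
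  \cO^+\otimes\cO_{D_n}\longrightarrow0.
\end{equation}

\begin{proposition}\label{prop:key}
  Let $\pi\colon Y\to X$ be a finite cover, and let $Z\subseteq Y$ be a
  horizontal prime divisor that does not lie over $D$. Put
  $\cI=\pi_*\cO_Y(-Z)$, and let $\fq\subseteq R^+$ be a radical ideal containing
  $\cI_\xi$, possibly the unit ideal. Suppose that $h\in\cI_\xi$ represents the
  germ of a global section of $\cI\otimes\cO_{D_n}$. Then
  \[
    (ps)^\delta h\in(s,p^n)\,\fq\qquad\text{for all }\delta.
  \]
\end{proposition}
\begin{proof}
  Fix an ample Cartier divisor $A$ on $X$ whose support does not contain $\xi$.

  \setcounter{step}{0}
  \begin{step}\label{step:baselocus}
    There are integers $k,\ell\ge1$ with the following property. For every
    horizontal prime divisor $\Gamma\subseteq Y$ that does not lie over $D$,
    there is a nonzero rational function $u$ on $Y$ such that
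    \begin{equation}\label{eq:effective}
      \Div(u)+kZ+\ell D-A\ge0
    \end{equation}
    and such that $\Gamma$ does not occur in this divisor.
  \end{step}
  Let $\widetilde{Y}\to Y_K$ be a resolution of singularities, and let
  $\widetilde{Z}$ be the strict transform of $Z_K$. Condition $(a)$ gives
  $D\cdot\widetilde{Z}>0$. For $m\gg0$, the divisor $M=\widetilde{Z}+mD$
  therefore satisfies $M\cdot\widetilde{Z}>0$ and $M^2>0$, and so it is nef and
  big. A curve $E$ with $M\cdot E=0$ has $D\cdot E=0$. By $(a)$, such a curve is
  either contracted in $Y_K$ or lies over $D$.

  Nakamaye's theorem \cite[Theorem 10.3.5]{Laz04} says that the augmented base
  locus of $M$ is the union of the curves $E$ with $M\cdot E=0$. For large and
  divisible $k$, the base locus of $\lvert kM-A\rvert$ is thus contained in this
  union. Put $\ell=km$. Pushing forward to $Y_K$, we find a function $u$ with
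  the required properties on $Y_K$. After multiplying $u$ by a power of $p$,
  the inequality \eqref{eq:effective} holds on $Y$.

  \begin{step}\label{step:vanishing}
    If $u$ satisfies \eqref{eq:effective} and $N\ge k$, then
    $(s^\ell u)^{1/N}h\in(s,p^n)R^+$.
  \end{step}
  Let $\cL=\cO^+((\ell D-A)/N)$ be the invertible fractional ideal of $\cO^+$
  that is locally generated by $f^{-1/N}$, where $f$ is a local equation of
  $\ell D-A$. We claim that
  \begin{equation}\label{eq:nosections}
    H^0(X,\cL\otimes\cO_{D_n})=0.
  \end{equation}
  The line bundles of degree zero on $D_n$ form a finite group, because $D_1$ is
  a geometrically integral curve over a finite field. We can therefore choose
  $j\ge\ell$ such that $\cO_{D_n}(jD)$ is trivial, and replace $\cL$ by
  $\cL(-jD)$ in \eqref{eq:nosections}. Since $D$ is nef, both $\cL(-jD)$ and
  $\cL(-(j+1)D)$ come from inverses of ample line bundles on a finite cover of
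  $X$. By Theorem \ref{thm:bhatt}$(ii)$, their reductions modulo $p^n$ have no
  cohomology in degrees $0$ and $1$. Twisting \eqref{eq:ses} by $\cL(-jD)$ now
  proves \eqref{eq:nosections}.

  If $e$ is a local section of $\cI$, then $e^Nuf$ is regular by
  \eqref{eq:effective}, because $N\ge k$. Multiplication by $u^{1/N}$ is thus an
  $\cO_X$-linear map $\cI\to\cL$. By \eqref{eq:nosections}, it kills every
  global section of $\cI\otimes\cO_{D_n}$. The stalk $\cL_\xi$ is generated by
  $s^{-\ell/N}$, so taking germs at $\xi$ proves Step \ref{step:vanishing}.

  \begin{step}
    End of the proof.
  \end{step}
  The ring $B=(\pi_*\cO_Y)_\xi$ is a two-dimensional semilocal normal domain.
  Consider all elements $w=zs^\ell u$, where $u$ satisfies \eqref{eq:effective}
  and $z\in B$ satisfies $\Div(z)\ge kZ$ on $\Spec(B)$. These elements lie in
  $B$. By Step \ref{step:baselocus}, a height one prime of $B$ that does not
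  contain $ps$ fails to contain some $w$. The maximal ideals of $B$ contain
  $ps$. Hence $ps$ lies in the radical of the ideal generated by finitely many
  of these elements, say $w_1,\ldots,w_r$.

  Each $z$ as above lies in $\cI_\xi$, so $z^{1/N}\in\fq$. By Step
  \ref{step:vanishing}, we get $w_i^{1/N}h\in(s,p^n)\fq$ for all $N\ge k$. We
  also have $p^nh\in(s,p^n)\fq$, because $h\in\fq$. Finally, Lemma
  \ref{lem:roots} gives
  $(ps)^\delta\in(p^n,w_1^{1/N},\ldots,w_r^{1/N})R^+$ for $N\gg0$.
\end{proof}

\section{Proof of Theorem \ref*{thm:criterion}}
We keep the notation of \S\ref{sect:key}. We regard $\bar V$ as the integral
closure of $V$ in $R^+$, and we put $\bar R=R\otimes_V\bar V\subseteq R^+$. The
group $G=\Aut(R^+/\bar R)$ is the absolute Galois group of the function field of
$X_{\bar K}$. It acts on $\cO^+$.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
  Suppose that $X$ is not a splinter. By Lemma \ref{lem:criterion}, there is an
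  integer $n$ such that $p^{n-1}\eta$ maps to zero in $H^2(X,\cO^+(-D)/p^n)$,
  where $\eta$ generates $H^2(X_n,\cO(-D))\cong V/p^n$.

  The group $H^2(X_1,\cO)$ is dual to $H^0(X_1,\cO(-D))=0$, so $H^2(X_n,\cO)=0$.
  Thus $\eta$ is the image of a class $\alpha\in H^1(D_n,\cO)$ under the
  connecting map. By \eqref{eq:ses} and Theorem \ref{thm:bhatt}$(iii)$, the
  class $p^{n-1}\alpha$ maps to zero in $H^1(X,\cO^+\otimes\cO_{D_n})$.

  Cover $D_1$ by finitely many affine open subsets $U_i\ni\xi$ of $X$ on which
  $D$ has an equation $s_i$. Represent $\alpha$ by functions
  $\alpha_{ij}\in\cO_X(U_i\cap U_j)$. Then there are $F_i\in\cO^+(U_i)$ with
  \begin{equation}\label{eq:cochain}
    F_j-F_i\equiv p^{n-1}\alpha_{ij}\mod(s_i,p^n)\,\cO^+(U_i\cap U_j).
  \end{equation}
  Put $\theta=1-\zeta_p$, so that $v(\theta)=1/(p-1)$. Since $p$ is odd, we can
  fix $\varpi\in\bar V$ such that
  \begin{equation}\label{eq:slack}
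    v(\varpi)>0\qquad\text{and}\qquad v(\theta\varpi^3)<1.
  \end{equation}

  \setcounter{step}{0}
  \begin{step}\label{step:invariance}
    For all $g\in G$, all $i$, and all $\delta$, we have
    $(ps)^\delta(gF_i-F_i)\in(s,p^n)R^+$. If $g$ is congruent to the identity
    modulo a height one prime $\fq\not\ni ps$ of $R^+$, then
    $(ps)^\delta(gF_i-F_i)\in(s,p^n)\fq$.
  \end{step}
  Choose a Galois finite cover $\pi\colon Y\to X$ on which the $F_i$ are defined
  and the congruences \eqref{eq:cochain} hold. Suppose first that $g$ lies in
  the inertia group of a horizontal prime divisor $Z^+\subseteq X^+$ that does
  not lie over $D$. Let $Z$ be its image in $Y$, and put $\cI=\pi_*\cO_Y(-Z)$.
  Then $g-1$ is an $\cO_X$-linear map $\pi_*\cO_Y\to\cI$ that kills the
  $\alpha_{ij}$. By \eqref{eq:cochain}, the elements $gF_i-F_i$ glue to a global
  section of $\cI\otimes\cO_{D_n}$. Proposition \ref{prop:key} now gives the
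  second assertion, as well as the first assertion for this $g$.

  The ideal
  $\fa=\{h\in R^+ : (ps)^\delta h\in(s,p^n)R^+\text{ for all }\delta\}$ is
  $G$-stable. The stabilizer of $F_i$ modulo $\fa$ is an open subgroup of $G$,
  and it contains all the inertia groups just considered. The corresponding
  finite cover of $X_{\bar K}$ is therefore unramified in codimension one away
  from $D$. By purity of the branch locus and condition $(b)$, this cover is
  trivial. The stabilizer is thus all of $G$.

  \begin{step}\label{step:tower}
    Construction of a Kummer tower $R_\infty\subseteq R^+$.
  \end{step}
  Choose $x\in R$ whose image in the function field of $D_1$ is not a $p$-th
  power. Then $ds$ and $dx$ form a basis of $\Omega_{R/V}$, so $R$ is
  essentially \'etale over $V[s,x]$. Let $V'$ be the ring of integers of a
  finite extension of $K$. The ring
  \[
    (R\otimes_VV')[\sigma,\tau]/(\sigma^N-s,\ \tau^{p^e}-x)
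  \]
  is a two-dimensional regular local ring, because its quotient by $\sigma$ and
  a uniformizer of $V'$ is a field. After choosing compatible roots of $s$ and
  $x$, we may view these rings as subrings of $R^+$. Their union is the normal
  domain
  \begin{equation}\label{eq:grading}
    R_\infty=R\otimes_{V[s,x]}\bar V\bigl[s^{\QQ_{\ge0}},x^{1/p^\infty}\bigr]
    =\bigoplus_{\lambda,\nu}\bar R\cdot s^\lambda x^\nu,
  \end{equation}
  where $\lambda\in\QQ\cap[0,1)$ and $\nu\in\ZZ[1/p]\cap[0,1)$. The group $G$
  acts on each summand through a character, which is nontrivial unless
  $\lambda=\nu=0$. By \'etale base change, Frobenius induces a bijection
  $R_\infty/p^{1/p}\to R_\infty/p$. The $p$-adic completion of $R_\infty$ is
  therefore perfectoid \cite[Lemma 3.10]{BMS18}.

  A normal domain that is a finite extension of a two-dimensional regular local
  ring is free over it. Hence every ideal of $R_\infty$ is contracted from
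  $R^+$. For rational $a\in(0,1)$, the ideal $(s^a,p^n)R_\infty$ is homogeneous
  for \eqref{eq:grading}. Writing $J_a=(s^a,p^n)R^+$, we obtain
  \begin{equation}\label{eq:contract}
    J_a\cap R_\infty=(s^a,p^n)R_\infty\qquad\text{and}\qquad
    J_a\cap\bar R=(s,p^n)\bar R.
  \end{equation}

  \begin{step}\label{step:descend}
    There are $r_i\in\bar R$ such that $\theta\varpi^3F_i\equiv r_i$ modulo
    $J_a$ for all rational $a\in(0,1)$.
  \end{step}
  Fix $a$ and $i$, and write $F=F_i$. Apply Step \ref{step:invariance} with
  $\delta\le\min\{1-a,v(\varpi)\}$. Since $s$ is a nonzerodivisor on $R^+/p^n$,
  there is for each $g\in G$ a unique $b_g\in R^+/p^n$ such that
  \begin{equation}\label{eq:bg}
    \varpi(gF-F)=s^ab_g\qquad\text{in }R^+/p^n.
  \end{equation}
  The group $H=\Aut(R^+/R_\infty)$ fixes $s^a$, so $b$ restricts to a locally
  constant cocycle on $H$.

  We check the hypothesis of Lemma \ref{lem:descent}$(ii)$. Let $g\in H$ be
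  congruent to the identity modulo a prime $\fq\not\ni p$ of $R^+$. Such a prime
  has height at most one. If $\fq=0$, then $g=1$. If $s\in\fq$, then $\fq$ lies
  over the generic point of $D_{\bar K}$, which has residue characteristic zero.
  Its inertia group in $G$ is then $\widehat{\ZZ}(1)$ and acts faithfully on the
  roots of $s$, so again $g=1$. In the remaining case, the second assertion of
  Step \ref{step:invariance} gives $b_g\in\fq(R^+/p^n)$.

  By Lemma \ref{lem:descent}$(ii)$, there is $\beta\in R^+/p^n$ such that
  $\varpi^2F-s^a\beta$ is $H$-invariant in $R^+/p^n$. By Lemma
  \ref{lem:descent}$(i)$, there is $F'\in R_\infty$ with
  $\varpi^3F\equiv F'$ modulo $J_a$. By \eqref{eq:bg} and \eqref{eq:contract},
  we have
  \[
    gF'-F'\in(s^a,p^n)R_\infty\qquad\text{for all }g\in G.
  \]
  Consider a component of $F'$ in \eqref{eq:grading} with
  $(\lambda,\nu)\ne(0,0)$. Modulo $(s^a,p^n)R_\infty$, it is killed by $1-\zeta$
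  for some root of unity $\zeta\ne1$. Every such $1-\zeta$ divides $\theta$ in
  $\bar V$. Hence $\theta\varpi^3F$ is congruent modulo $J_a$ to an element of
  $\bar R$. By \eqref{eq:contract}, the class of this element modulo
  $(s,p^n)\bar R$ does not depend on $a$. This proves Step \ref{step:descend}.

  \begin{step}
    End of the proof.
  \end{step}
  Choose $V'$ as in Step \ref{step:tower}, large enough that
  $\theta,\varpi\in V'$ and that all $r_i$ lie in $R'=R\otimes_VV'$. Put
  $X'=X\otimes_VV'$ and $D'=D\otimes_VV'$. The scheme $D'_n$ is irreducible and
  Cohen--Macaulay, and its local ring at the generic point is $R'/(s,p^n)$.

  We claim that $r_i$ is regular on the part of $D'_n$ lying over $U_i$. Let
  $(T,\fm)$ be the local ring of $X'$ at a closed point of this part. The module
  \[
    Q=\operatorname{coker}\bigl(T/(s_i,p^n)\longrightarrow R'/(s_i,p^n)\bigr)
  \]
  is $\fm$-power torsion, and $Q\otimes_TT^+$ is the cokernel of
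  $T^+/(s_i,p^n)\to R^+/(s_i,p^n)$. By Step \ref{step:descend}, we have
  $s_i^\delta r_i\equiv s_i^\delta\theta\varpi^3F_i$ modulo $(s_i,p^n)R^+$ for
  all $\delta$, and the right side lies in $T^+$. Lemma \ref{lem:almostzero}
  shows that $r_i$ maps to zero in $Q$. This proves the claim.

  By \eqref{eq:cochain}, \eqref{eq:contract}, and Step \ref{step:descend}, the
  equality $r_j-r_i=\theta\varpi^3p^{n-1}\alpha_{ij}$ holds at the generic point
  of $D'_n$. It therefore holds on the whole part of $D'_n$ over $U_i\cap U_j$.
  Thus $\theta\varpi^3p^{n-1}\alpha=0$ in $H^1(D'_n,\cO)$, and so
  $\theta\varpi^3p^{n-1}\eta=0$ in $H^2(X'_n,\cO(-D))\cong V'/p^n$. Since $\eta$
  generates this module, we have contradicted \eqref{eq:slack}.
\end{proof}

\section{Proofs of Theorems \ref*{thm:cone} and \ref*{thm:main}}
We begin with the statement about cones.

\begin{proof}[Proof of Theorem \ref{thm:cone}]
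  Let $d$ be the relative dimension of $X$. Let
  $q\colon P=\PP(\cO_X\oplus L)\to X$ be the projection, and let $\Sigma_0$ and
  $\Sigma_\infty$ be its two standard sections. Then
  $\omega_P\cong q^*\omega_X(-\Sigma_0-\Sigma_\infty)$. Fix $n$ and a finite
  cover $P'\to P$. By Lemma \ref{lem:criterion}, $P$ is a splinter provided that
  the map
  \begin{equation}\label{eq:conemap}
    H^{d+1}(P_n,\omega_P)\longrightarrow H^{d+1}(P'_n,\omega_P)
  \end{equation}
  is always injective.

  \setcounter{step}{0}
  \begin{step}
    Construction of a semistable curve.
  \end{step}
  Normalize an irreducible component of the geometric generic fiber of
  $P'\to X$. On the resulting smooth projective curve, choose points $c_0$ and
  $c_\infty$ over $\Sigma_0$ and $\Sigma_\infty$. Since the Jacobian is
  divisible, there is a rational function $\varphi$ with
  \[
    \Div(\varphi)=c_0-c_\infty+p^n\sum_{j=1}^rm_jc_j,
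  \]
  where the points $c_0,c_\infty,c_1,\ldots,c_r$ are distinct. These data are
  defined over the function field of an alteration $Y\to X$.

  Choose a projective model of the curve over $Y$ that maps to $P'$. After
  modifying $Y$, we may assume that this model and the closure of the marked
  points are flat \cite[Premi\`ere partie, Th\'eor\`eme 5.2.2]{RG71}. Temkin's
  theorem \cite[Theorem 1.5]{Tem10} says that, after a further alteration of the
  base, such a marked curve has a semistable modification with the same generic
  fiber. We thus obtain a normal alteration $\mu\colon Y\to X$, a proper
  semistable curve $f\colon W\to Y$, and an $X$-morphism $W\to P'$, such that
  the marked points extend to disjoint sections of the smooth locus of $f$. We
  use the same letters for these sections. The scheme $W$ is normal, since $Y$
  is normal and $f$ is semistable with smooth generic fiber.

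  \begin{step}\label{step:dlog}
    There is a section $\psi\in H^0(W_n,\omega_{W/Y}(c_0+c_\infty))$ with
    residue $1$ along $c_0$.
  \end{step}
  The relative form $d\varphi/\varphi$ is a section of
  $\omega_{W/Y}(c_0+c_\infty+c_1+\cdots+c_r)$ on the generic fiber of $f$. At a
  point of codimension one outside the generic fiber, $f$ is smooth, so
  $\varphi$ is the product of a unit and a rational function on $Y$. Hence
  $d\varphi/\varphi$ is regular there. By normality, it is a global section. Its
  residues along $c_0$ and $c_j$, for $1\le j\le r$, are $1$ and $p^nm_j$. The
  residue sequence
  \[
    0\longrightarrow\omega_{W/Y}(c_0+c_\infty)\longrightarrow
    \omega_{W/Y}(c_0+c_\infty+c_1+\cdots+c_r)\longrightarrow
    \bigoplus_{j=1}^r\cO_{c_j}\longrightarrow0
  \]
  stays exact modulo $p^n$. The reduction of $d\varphi/\varphi$ is therefore the
  required section $\psi$.

  \begin{step}
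    The map \eqref{eq:conemap} is injective.
  \end{step}
  Pullback along $W\to P$ maps the first of the following exact sequences to the
  second:
  \begin{gather*}
    0\longrightarrow\cO_{P_n}(-\Sigma_0-\Sigma_\infty)\longrightarrow
    \cO_{P_n}(-\Sigma_\infty)\longrightarrow\cO_{\Sigma_0}/p^n\longrightarrow0,\\
    0\longrightarrow\cO_{W_n}(-c_0-c_\infty)\longrightarrow
    \cO_{W_n}(-c_\infty)\longrightarrow\cO_{c_0}/p^n\longrightarrow0,\\
    0\longrightarrow\omega_{W_n/Y_n}\longrightarrow
    \omega_{W_n/Y_n}(c_0)\longrightarrow\cO_{c_0}/p^n\longrightarrow0.
  \end{gather*}
  Multiplication by $\psi$ maps the second to the third, and it induces the
  identity on the last term by Step \ref{step:dlog}. The connecting map
  $\cO_{Y_n}\to R^1f_*\omega_{W_n/Y_n}$ of the third sequence is split by the
  trace, up to sign. Twist all three sequences by $\omega_X$ and take
  cohomology. The composition
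  \begin{align*}
    H^d(X_n,\omega_X)&\overset{\partial}{\longrightarrow}H^{d+1}(P_n,\omega_P)
    \longrightarrow H^{d+1}(P'_n,\omega_P)\\
    &\longrightarrow H^{d+1}(W_n,\omega_{W/Y}\otimes\omega_X)
    \longrightarrow H^d(Y_n,\mu^*\omega_X)
  \end{align*}
  is then $\pm\mu^*$, which is injective by Lemma \ref{lem:criterion}. The map
  $\partial$ is bijective because $Rq_*\cO_{P_n}(-\Sigma_\infty)=0$. Hence
  \eqref{eq:conemap} is injective, and $P$ is a splinter.

  \begin{step}
    The section ring $S=\bigoplus_{m\ge0}H^0(X,L^m)$ is a splinter.
  \end{step}
  The scheme $T=\Spec_X(\bigoplus_{m\ge0}L^m)$ is open in $P$. It has
  $H^0(T,\cO)=S$, and it is birational to $\Spec(S)$. It suffices to split a
  finite extension of domains $S\subseteq S'$. Let $\pi\colon P'\to P$ be the
  normalization in the fraction field of $S'$. A splitting of
  $\cO_P\to\pi_*\cO_{P'}$ gives an $S$-linear map $H^0(\pi^{-1}(T),\cO)\to S$
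  that sends $1$ to $1$. Its source contains $S'$, so we may restrict it to
  $S'$.
\end{proof}

It remains to apply these results to Example \ref{ex:cusp}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let $X$ and $D$ be as in Example \ref{ex:cusp}.

  For $(i)$, let $p$ be odd. By Theorems \ref{thm:criterion} and \ref{thm:cone},
  both $X_{\ZZ_p}$ and $S\otimes\ZZ_p$ are splinters. For rings, the splinter
  property is local, descends along faithfully flat maps, and passes to
  completions of excellent local rings
  \cite[Lemma 2.3, Proposition 2.11, and Theorem C]{DT23}. Hence $\widehat{S}_p$
  is a splinter, and so is the localization of $S$ at any prime containing $p$.
  The remaining local rings of $S[1/2]$ are normal $\QQ$-algebras, which are
  splinters by the trace map. This proves $(i)$.\medskip

  From now on, let $K$ be $\QQ$ or $\QQ_p$, and write $X$ and $D$ for the fibers
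  over $K$. The divisor $D$ is nef and has positive degree on every other
  integral curve. It follows that
  \begin{equation}\label{eq:rigid}
    \text{$D$ is the only effective $\RR$-divisor on $X$ that is numerically
    equivalent to $D$.}
  \end{equation}
  At the cusp, there are regular parameters $y_1,y_2$ of $X$ in which $D$ has
  equation $y_2^2-y_1^3$. The monomial valuation with weights $(2,3)$ has log
  discrepancy $5-6=-1$ for $(X,D)$. Together with \eqref{eq:rigid}, this proves
  $(ii)$.\medskip

  For $(iii)$, let $\Lambda$ be the localization of $S\otimes\QQ$ or of
  $\widehat{S}_p$ at the prime generated by $S_{>0}$. Its residue field is
  $K=\QQ$ or $K=\QQ_p$, respectively. It suffices to show that $\Lambda$ is not
  of log canonical type. Base changing the total space of $L^{-1}$ to $\Lambda$
  gives a proper birational morphism $\rho\colon T\to\Spec(\Lambda)$. The scheme
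  $T$ is regular, and the closed fiber of $\rho$ is the divisor $X$, with normal
  bundle $L^{-1}$.

  Suppose that $(\Spec(\Lambda),\Delta)$ is log canonical with $\Delta\ge0$.
  Write
  \[
    K_T+\Delta_T+eX=\rho^*(K_\Lambda+\Delta),
  \]
  where $\Delta_T$ is the strict transform of $\Delta$ and $e\le1$. Restricting
  to $X$, we get
  \[
    \Delta_T\rvert_X+(1-e)L\equiv D.
  \]
  Intersecting with $D$ shows that $e=1$. Then $\Delta_T\rvert_X=D$ by
  \eqref{eq:rigid}.

  At the cusp, let $t$ be an equation of $X$ in $T$, and lift $y_1,y_2$ to $T$.
  Each component of $\Delta_T$ has a local equation that is congruent modulo $t$
  to a unit times a power of $y_2^2-y_1^3$. For $N\gg0$, the monomial valuation
  with weights $(N,2,3)$ in $(t,y_1,y_2)$ therefore takes the value $6$ on
  $\Delta_T$. Its log discrepancy for $(T,X+\Delta_T)$ is $(N+5)-N-6=-1$. This
  contradicts log canonicity.
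\end{proof}

\end{document}
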